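\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}\newcommand{\ol}{\overline}
\newcommand{\bd}{\partial}\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{theorem}{Theorem}\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}\newtheorem*{condition}{Condition}
\theoremstyle{remark}\newtheorem{remark}{Remark}

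\begin{document}
\title[Quasi-Projectivity over the Integers]
{Quasi-Projectivity over the Integers\\ of Moduli Spaces of\\
Non-Uniruled Polarized Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that reduced moduli spaces of smooth polarized varieties with
pseudo-effective canonical class are quasi-projective over $\Z$. This
includes all non-uniruled varieties, in every dimension and every
characteristic. In positive characteristic the result holds for the full
scheme structure.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Mumford developed geometric invariant theory in order to construct moduli
of polarized varieties as quasi-projective schemes over $\Z$, and he did
so for curves and abelian varieties \cite{git}. In characteristic zero,
Viehweg \cite{v} proved quasi-projectivity when the canonical class is
semi-ample. Koll\'ar \cite{ko90} and Fujino \cite{fu} treated stable
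varieties, and Jiang \cite{ji} recently treated the normalized moduli
spaces of klt good minimal models.

Schumacher and Tsuji \cite{st} asserted that every separated moduli space
of complex polarized manifolds is quasi-projective, with the non-uniruled
case as their main application. Koll\'ar \cite{ko06} found counterexamples
among rational varieties, and the paper was retracted because the Lelong
numbers of its metric need not vanish. Koll\'ar singled out the
non-uniruled varieties whose canonical class is not nef as the case that
remains open.

Much less is known in positive and mixed characteristic. The closest
results are those of Patakfalvi \cite{pa14,pa17} on complete moduli spaces
of canonically polarized varieties. For non-minimal varieties there are
two further obstacles. The minimal model program is not available, and
plurigenera can jump \cite{br}, so that determinants of pluricanonical
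direct images do not define line bundles on the moduli space.

Let $H$ be a locally closed, $PGL_r$-invariant subscheme of a Hilbert
scheme of $\PP^{r-1}_\Z$, with fixed Hilbert polynomial. Assume that its
geometric points are smooth connected varieties $X$, embedded by complete
linear systems, such that $K_X$ is pseudo-effective. The last condition
holds for every non-uniruled variety \cite{mimo,bdpp,fl}, and it is open
and closed (Remark~\ref{open}). Such varieties are not ruled. Hence the
action is proper \cite{mamu}, and the moduli space $M=H/PGL_r$ is a
separated algebraic space of finite type over $\Z$ \cite{kemo}.

\begin{theorem}\label{main}
The moduli space $M$ is a scheme. Every closed subscheme $M'\subset M$
such that $M'_\Q$ is reduced is quasi-projective over $\Z$. In particular,
$M_{red}$ is quasi-projective over $\Z$, and $M\otimes k$ is
quasi-projective for every field $k$ of positive characteristic.
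\end{theorem}

We do not prove quasi-projectivity for non-reduced structures in
characteristic zero. As in \cite{st}, the theorem concerns quotients of
Hilbert schemes, and boundedness questions play no role.

We follow the two-step plan of \cite{st}, with non-archimedean weights in
place of hermitian metrics. The first step produces a line bundle. We
carry out Siu's induction for the extension of pluricanonical forms
\cite{siu}, in the form given to it by P\u aun \cite{pau}, with Wronskians
in place of $L^2$-estimates. This works over $\Z$. It implies that the
determinants of the direct images of $m(K+\alpha L)$ have an asymptotic
leading term which commutes with base change, although the individual
determinants do not. This term is a real line bundle whose Lelong numbers
do vanish. As in the work of Keel \cite{keel}, we use that numerically
trivial line bundles over finite fields are torsion.

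The second step is a criterion for quasi-projectivity which applies to
non-normal spaces. It combines an algebraic version of Richberg's gluing
\cite{ri} with Viehweg's idea of deducing stability from positivity at the
boundary of the orbits.

\section{Non-archimedean weights}\label{weights}
Line bundles are written additively and may have rational or real
coefficients. An integral scheme of finite type over $\Z$ is
\emph{horizontal} if it dominates $\operatorname{Spec}\Z$, and
\emph{vertical} otherwise.

A \emph{valued point} of $Y$ is a point $v\in Y(K)$, where $K$ is an
algebraically closed, complete non-archimedean field with
$|K^*|=\R_{>0}$. We also write $e^t$ for a scalar of that absolute value.
Up to extension of $K$, the valued points form the Berkovich space
$Y^\an$ over the trivially normed ring $\Z$. A \emph{divisorial valuation}
of an integral scheme is a non-negative multiple of $\ord_E$, for a prime
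divisor $E$ on a normal projective model. A \emph{divisorial point} of $Y$
is a divisorial valuation of an integral closed subscheme. Morphisms
preserve divisorial points.

Let $Y$ be the complement of an effective $\Q$-Cartier divisor $\bd$ in a
reduced projective scheme $\ol Y$, and put $\bd(v)=v(\bd)$. As in
\cite{yz}, errors will be measured by multiples of $\bd$. The set
$\{\bd\le1\}\subset Y^\an$ is compact. Raising the absolute value to a
power rescales $\bd$. Hence a quantity which rescales in the same way, and
is at most $c$ on this set, is at most $c\bd$ everywhere. We refer to this
as \emph{homogeneity}.

\begin{definition}
A \emph{model} of a line bundle $\theta$ on $Y$ is an extension of
$\theta$ to a blow-up of $\ol Y$ with center in the boundary. A
\emph{weight} on $\theta$ is $-\log$ of a family of norms on its fibers at
valued points. We identify a model with the weight it defines.
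\end{definition}

Thus adding a boundary divisor $D$ to a model adds $v(D)$ to its weight.
Two models differ by $O(\bd)$. An inequality between models can be checked
at the divisorial valuations of the components of $Y$.

A \emph{system} for $B$ is a finite set $V$ of sections of some multiple
$kB$, regarded as formal $k$-th roots. Products $VW$ and powers $V^j$
consist of all products of elements. The weight of $V$ is
$\varphi_V=\max_{s\in V}\log|s|$. If $B$ has a model, $|V|$ denotes the
pointwise maximum of the norms.

Besides de Jong's alterations \cite{dj} and flattening by blow-ups, we use
the following results.
\begin{itemize}
\item[(A)] Smooth morphisms induce open maps of Berkovich spaces (cf.\
\cite{lp}).
\item[(B)] The normalization of a flat $\cO_K$-scheme of finite type with
reduced generic fiber is finite, and it has reduced special fiber
\cite{blr}. For a smooth projective variety and a model line bundle, the
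supremum norm $\|\cdot\|$ on sections therefore has an orthonormal basis
and commutes with extension of $K$. It is the maximum over the finitely
many \emph{Shilov points}, which correspond to the components of that
special fiber.
\item[(C)] Let $Y$ be regular and projective over a perfect field, or
regular, flat and projective over $\Z_p$. There is a line bundle $A_0$
such that the base ideals satisfy $\fb(jB)\subset\fb(B+A_0)^j$ for all
line bundles $B$ and all $j\ge1$. Indeed, for $D\in|jB|$ the multiplier or
test ideal $\tau$ of $D/j$ satisfies $\cO(-D)\subset\tau^j$ by
subadditivity, and $\tau\otimes(B+A_0)$ is globally generated for a fixed
$A_0$. See \cite{del}, \cite{mus} and \cite[Theorem~B]{test}.
\item[(D)] Fix a line bundle $\theta_\Q$ on $Y_\Q$. For $Y'$ of finite
type over $Y$, consider the $\Q$-line bundles on $Y'$ together with an
isomorphism to $\theta_\Q$ over $Y'_\Q$. These form a stack for the
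h-topology \cite{w2}. This is an exactness statement for $\Q$-vector
spaces, so it remains true with real coefficients.
\end{itemize}

The \emph{asymptotic order} of $B$ at $v$ is
$v\|B\|=\sup_{A'}\inf_s v(s)$. Here $A'$ is ample, $B+A'$ is rational, and
$s$ is a $\Q$-section of $B+A'$. The following use of test ideals is
familiar from \cite{mus,gjkm}.

\begin{lemma}\label{reg}
Let $\ol T$ be regular, integral and projective over $\Z$. Let $B$ be a
$\Q$-line bundle and $D$ an effective $\Q$-divisor with $v\|B\|\le v(D)$
for all divisorial valuations $v$. Then for every ample $\Q$-line bundle
$A'$ there is a system $V$ for $B+A'$ with $\varphi_V\ge B+A'-D$.
\end{lemma}
\begin{proof}
Apply (C) to $k(B+A'/2)$, with $k$ large and divisible. Testing on Rees
valuations shows that $\cO(-kD)$ is integral over $\fb(k(B+A'))$ on the
fiber over $\Q$, hence away from finitely many primes. The same argument
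over $\Z_p$ or $\mathbb F_p$ applies to each remaining prime, after $k$ is
replaced by a multiple.
\end{proof}

\section{Models of the universal family}\label{models}
Until the end of Section~\ref{proofcrit} we assume that $H$ is reduced and
connected. Let $f:\cX\to H$ be the universal family, with fibers $X_v$ of
dimension $n$ and degree $d$. Put $G=SL_r$, $\omega=\omega_{\cX/H}$ and
$L=\cO(1)$. Let $x_1,\dots,x_r$ be the coordinates.

Powers of $L$ and $\omega$ descend to $\cY=\cX/G$. Choose a
compactification $\ol\cY\to\ol M$ by algebraic spaces \cite{clo} on which
$L$ stays relatively ample, and extend $\omega$ to a blow-up of the
boundary. Let $\ol H$ be a boundary blow-up of the closure of $H$ in the
Hilbert scheme which dominates $\ol M$. We may assume that
$\ol H\setminus H$ is the support of an effective $\Q$-Cartier divisor
$\bd$. Compactify $\cX$ so that it is finite over
$\ol\cY\times_{\ol M}\ol H$. By pull-back we get models of $L$ and
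$\omega$.

Choose an ample bundle $A$ on $\ol H$, linearized on $H$, such that
$A-\bd$ and $\Lambda=L+A$ are ample. Fix a system $U$ for $\Lambda$ with
$|U|=1$ which embeds the fibers. On a fiber $X_v$ we trivialize $A$ by a
vector of norm one. The letter $c$ denotes varying constants that are
independent of $v$.

\begin{definition}
An \emph{orbit point} is a valued point $v=gx$, where $g\in G(K)$ and $x$
is a point of $H$ over a trivially valued subfield of $K$. We put
$|g|=\max|g_{ij}|\ge1$.
\end{definition}

Our models come from $\ol\cY$. Hence, at an orbit point, the norms on $L$
and $\omega$ are those of the smooth model $X_x\otimes\cO_K$, and
$\max_i\|x_i\|=|g|$. A weight on a linearized bundle over $H$ becomes a
number at $gx$, by comparison with the constant norm at $x$. Comparing
models on $G\times H$ gives a constant $c_0$ with
\begin{equation}\label{orbit}
\bd(gx)\le c_0\log|g|,\qquad |A(gx)|\le c_0\log|g|.
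\end{equation}
We fix a rational $\alpha>0$ with $d\alpha\le1/2$ and
$2d\alpha c_0\le1/8$, and we put
$$
N_0=\omega+\alpha L+d\alpha^2A.
$$
This bundle is big on every fiber, because $K_X$ is pseudo-effective. It
will be essential that the coefficient of $A$ is quadratic in $\alpha$.

\section{Extension of adjoint forms by Wronskians}\label{wronski}
Let $V,W$ be systems for the same bundle on $X_v$. We say that $V$
\emph{dominates} $W$ if $|W|\le|V|$ and if $W^j$ lies in the subsheaf
generated by $V^j$ for all sufficiently divisible $j$.

\begin{lemma}\label{lift}
Let $V$ dominate $W$, let $a>0$, and let $U'$ be a system for $a\Lambda$
on $X_v$ with $|U'|\le1$. For sufficiently divisible $k$, the $K$-span of
$(VU^a)^k$ contains every section that lies in the ideal of $V^k$. Its
$\cO_K$-span contains $\lambda(WU')^k$, where $\lambda\in K^*$ is
independent of $k$.
\end{lemma}
\begin{proof}
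The system $VU^a$ embeds the blow-up of $X_v$ along the ideal of $V$, so
the first claim follows from Serre vanishing. Hence the graded
$\cO_K$-algebras generated by $VU^a$ and by $VU^a\cup WU'$ have the same
$K$-span in large degrees. The second is finite over the first by the
valuative criterion, since $|WU'|\le|VU^a|$. In large degrees the quotient
is a finitely generated module of $\cO_K$-torsion.
\end{proof}

Let $q=(n+1)k$ and $\mu=\binom{n+q}{n}$. The bundle of relative principal
parts of order $q$ of $kB$ has rank $\mu$ and determinant
$k\mu(\omega+B)$. Thus $\mu$ sections $t_i$ of $kB$ have a
\emph{Wronskian}, which is a section of $k\mu(\omega+B)$. It is the
determinant of their Taylor coefficients, and it commutes with base
change. The $t_i$ may be twisted by different line bundles from $H$. If
$B$ is a combination of $\omega$, $L$ and $A$, then on $X_v$
\begin{equation}\label{cauchy}
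\|\mathrm{Wr}(t_1,\dots,t_\mu)\|\le e^{ck\mu\bd(v)}\textstyle\prod\|t_i\|.
\end{equation}
To see this, note that the ideal of the non-smooth locus of the
compactified family contains a power of the ideal of $\bd$. By Hensel's
lemma, each $y\in X_v(K)$ is the center of an open unit polydisk with
coordinates $z_i$, all of whose points have the same reduction, and such
that $|dz_1\wedge\dots\wedge dz_n|(y)\le e^{c\bd(v)}$. The model of $kB$
is trivial on this polydisk, so \eqref{cauchy} is Cauchy's estimate.

\begin{proposition}\label{ext}
There is a constant $c_1$ with the following property. Let $W$ be a system
for $N_0$ on $X_v$. Assume that $|W|\le e^{-c_1\bd(v)}$, or that $v=gx$ is
an orbit point and $|W|\le|g|^{\alpha/2}$. Then for every $m\ge0$ there is
a system $V$ for $mN_0+(n+2)\Lambda$ on $\cX$ which dominates
$e^{-1}W^mU^{n+2}$ on $X_v$ and satisfies $|V|\le e^{c_1m\bd}$ on all
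fibers.
\end{proposition}
\begin{proof}
We use induction on $m$, with $a_m=n+2-2^{-m}$ in place of $n+2$ and
$\exp(2^{-m}-1)$ in place of $e^{-1}$. For $m=0$ take $V=U^{n+1}$.

Given $V$ for $m$, put $a=a_{m+1}$. Let $k$ be large and divisible, and
let $\mu'=\lceil(1-d\alpha)\mu\rceil$. Form all Wronskians of $\mu'$
sections from the first and $\mu-\mu'$ sections from the second of the
sets
$$
\textstyle\bigcup_i x_i^{\alpha k}(VU^{a-a_m})^k
\qquad\text{and}\qquad (VU^{a-a_m+\alpha})^k .
$$
They form a system for
$mN_0+a\Lambda+\omega+\alpha L+\alpha(1-\mu'/\mu)A$. Multiplying by a
generating system for a non-negative multiple of $A$, we get a system $V'$
for $(m+1)N_0+a\Lambda$. The upper bound for $V'$ follows from
\eqref{cauchy} and $\|x_i\|\le e^{c\bd}$.

Let $\ell_1,\dots,\ell_r$ be linear forms of norm at most one on $X_v$.
Let $Q$ be the system of Wronskians of $\mu'$ sections $x_i^{\alpha k}u$
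and $\mu-\mu'$ sections $u'$, where $u,u'$ are monomials in the $\ell_j$
of degrees $ak$ and $(a+\alpha)k$. A common factor of the $t_i$ comes out
of the Wronskian with exponent $\mu$. So Lemma~\ref{lift} and
multilinearity show that, for large $k$, the system $V'$ dominates
$$
\exp(2^{-m-1}-1)\cdot\{s^m:s\in W\}\cdot Q .
$$
We claim that the $\ell_j$ can be chosen so that $|Q|$ is everywhere at
least the assumed bound for $|W|$. Then $Q$ has no base points, and
$\{s^m\}\cdot Q$ dominates $W^{m+1}U^a$. The inclusion of ideals here
follows from the pigeonhole principle, since one factor $W$ is to spare.

In the first case take $\ell_j=e^{-c\bd(v)}x_j$. For a choice of $n+1$
coordinates $x_{i_0},\dots,x_{i_n}$ put $z_j=x_{i_j}/x_{i_0}$ and
$dz=dz_1\wedge\dots\wedge dz_n$. The sections $x_{i_0}^{n+2}dz$ generate
$\omega+(n+2)L$. So at each point of $X_v$ there is a choice for which
both $x_{i_0}$ and $x_{i_0}^{n+1}dz$ have norm at least $e^{-c\bd(v)}$.
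The sections $x_{i_0}^{(a+\alpha)k}z^J$ with $|J|\le q$ have Wronskian
$\pm(x_{i_0}^{a+\alpha}dz)^{k\mu}$. Hence $|Q|\ge e^{-c\bd(v)}$, with $c$
independent of $m$.

In the second case let the $\ell_j$ be the coordinates of the smooth model
$X_x\otimes\cO_K$. Along each $\cO_K$-point, the monomials $u$ generate
the $q$-jets, and so do the $u'$. Choose $i$ with $\|x_i\|=|g|$. The
reduction of $x_i/|g|$ is a non-zero linear form, so its multiplicity at
any point is at most $d$. Multiplication by its $\alpha k$-th power on
$q$-jets has rank at least $\binom{n+q-d\alpha k}{n}\ge\mu'$. Thus $\mu'$
of the sections $(x_i/|g|)^{\alpha k}u$ have jets which are independent
modulo the maximal ideal. Completing them to a basis by monomials $u'$, we
get $|Q|\ge|g|^{\alpha\mu'/\mu}\ge|g|^{\alpha/2}$.
\end{proof}

\begin{remark}\label{open}
The first case uses neither the group action nor any assumption on the
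other fibers, and $\alpha$ may be arbitrarily small. Letting $m\to\infty$
and $\alpha\to0$, we see that pseudo-effectivity of $K_X$ is stable under
generization. It is stable under specialization by semicontinuity. So it
is an open and closed condition.
\end{remark}

We now fix the model
$$
N=\omega+\alpha L+2d\alpha^2A+c_1\bd .
$$
Apply Proposition~\ref{ext} with $\alpha/2$ in place of $\alpha$, and
multiply by coordinates and by sections of $A$. For large $m$ this gives a
$\Q$-section of $mN-\Lambda$ on $\cX$ which is non-zero on a given fiber.
By Noetherian induction there are $\gamma>0$ and a system $\Sigma$ for
$N-\gamma\Lambda$ which vanishes identically on no fiber. After enlarging
$c_1$ we have $|\Sigma|\le1$.

Let $R_l$ be the finitely generated group of sections of $lN$ on $\cX$ of
norm at most one. Degrees will always be sufficiently divisible. Put
$b=(n+3)/\gamma$. Applying Lemma~\ref{lift} to $V\Sigma^b$, with $V$ from
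Proposition~\ref{ext}, gives the following.

\begin{corollary}\label{span}
Let $W$ be a system for $N$ on $X_v$ with $|W|\le e^{-h}$, where
$h=2c_1\bd(v)$, or $v=gx$ and $h=c_1\bd(v)-\frac\alpha2\log|g|$. Let
$\sigma\in\Sigma U^\gamma$. For every $m$ and all sufficiently divisible
$k$:
\begin{itemize}
\item[(i)] the $\cO_K$-span of $R_{(m+b)k}$ contains
$e^{-2k}(W^m\sigma^b)^k$;
\item[(ii)] for some $l$ independent of $k$, the $K$-algebra generated by
$R_l$ contains $\sigma^{bk}t$ for every section $t$ of $mkN$ in the ideal
of $W^{mk}$.
\end{itemize}
\end{corollary}

\section{Lattices of sections}\label{lattices}
The \emph{elementary divisors} $e_1\le e_2\le\dots$ of a finitely
generated $\cO_K$-module $\Gamma$ of sections on $X_v$, or of a set of
generators, are defined by
$$
e_1+\dots+e_j=-\log\max_{s_i\in\Gamma}\|s_1\wedge\dots\wedge s_j\| .
$$
Thus $e_j\le t$ if and only if $\Gamma$ contains $e^{-t}$ times an
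orthonormal family of $j$ sections. The next lemma uses valuations as in
\cite{lm} and compressions as in \cite{gt}.

\begin{lemma}\label{count}
For each model of $N$ there is a constant $c$ with the following property.
If $W$ is an orthonormal family of $j$ sections of $lN$ on $X_v$, then the
products of $k$ of its elements include an orthonormal family of at least
$(j-cl^{n-1})k^n$ sections.
\end{lemma}
\begin{proof}
Fix a very ample $B$ on the compactified family with $B-N$ semi-ample. Let
$Y_i$ be the components of the reduced special fiber given by (B). A
general projection by sections of $B$ gives finite maps $Y_i\to\PP^n$ of
bounded total degree. We filter the span of the reductions of $W$ by
vanishing on $Y_1,Y_2,\dots$, and multiply by a general section of
$l(B-N)$. This reduces us to bounding the dimension of the $k$-th power of
a space of sections of $lB$ on one $Y_i$.

Extend the lexicographic monomial valuation of $\PP^n$ to $Y_i$. Its
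values lie in $\frac1e\Z^n$ with $e$ bounded. Values of sections of $lB$
have size $O(l)$, by the Newton polygon of the characteristic polynomial.
The dimension of a space of sections is the number of its values. So it
suffices to show $|kS|\ge(|S|-cl^{n-1})k^n$ for the $k$-fold sum of a set
$S\subset\Z^n$ of diameter $O(l)$.

Replace the intersection of $S$ with each line in a coordinate direction
by an initial segment of $\mathbb N$ of the same size. This does not
increase $|kS|$, so we may assume that $S\subset\mathbb N^n$ is closed
downwards. Then all but $cl^{n-1}$ points $s\in S$ satisfy
$s+\{0,1\}^n\subset S$. For these points the sets $ks+\{0,\dots,k-1\}^n$
are disjoint subsets of $kS$.
\end{proof}

\begin{proposition}\label{depth}
The volume of $N$ is the same on all fibers. Put
$\rho_m=\mathrm{vol}(N)\,m^n/n!$ and $C=2c_1+1$. For every $\varepsilon>0$
there is an $l$ such that, for all $v$, all multiples $m$ of $l$ and all
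$j\le(1-\varepsilon)\rho_m$,
$$
e_j(R_l^{m/l})\le Cm\,\bd(v).
$$
At orbit points we also have
$e_j(R_l^{m/l})\le m\bigl(c_1\bd(v)-\frac\alpha3\log|g|\bigr)$.
\end{proposition}
\begin{proof}
First fix $v$. Apply Corollary~\ref{span}(i) to a rescaled orthonormal
basis $W$ of $H^0(X_v,l_0N)$, with $l_0$ large, and to a $\sigma$ which is
non-zero on $X_v$. Multiplication by $\sigma^{bk}$ changes norms by a
factor $e^{O(k)}$, independently of $m$. Take $m$ large and use
Lemma~\ref{count}. For any $h'>h$ we find arbitrarily large $l$ with
\begin{equation}\label{pointwise}
e_j(R_l)<lh'\quad\text{for some }
j\ge(1-\varepsilon/2)\,\mathrm{vol}(N|X_v)\,l^n/n!.
\end{equation}
In particular $R_l$ has rank at least $j$ on the nearby fibers in the
Zariski topology. By Lemma~\ref{count} the volume does not drop under
generization. It does not rise, by semicontinuity, so it is constant.

The inequality in \eqref{pointwise} is an open condition on $v$. Indeed,
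let $t_i$ generate $R_l$. The inequality says that
$\|\sum a_it_i\|>e^{-lh'}\max|a_i|$ for all non-zero $a$ in some
$j$-dimensional subspace. The supremum norm is lower semicontinuous by
(A), projective spaces are proper, and the projection from a Grassmann
bundle is open by (A).

Cover the compact set $\{\bd\le1\}$ by finitely many such open sets, with
$h'=C$. Apply Lemma~\ref{count} on each of them and take a common multiple
of the degrees $l$. The first estimate follows by homogeneity. For the
second use the compact set of those $(g,x)\in(G\times H)^\an$ for which
$x$ is trivially valued and $\log|g|=1$.
\end{proof}

Given $\varepsilon$, take $l$ as in Proposition~\ref{depth}, and let $V$
be the system for $N$ given by generators of $R_l$. We may assume that
$R_l$ contains $(\Sigma U^\gamma)^l$, so that $V$ is birational on each
fiber. For rational $\kappa>0$ we define the \emph{truncated model}
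$$
N'=\max(\varphi_V,\,N-\kappa\bd).
$$
It is obtained by blowing up a fractional ideal which is trivial over $H$.
We show that $V$ generates most of its unit ball.

\begin{proposition}\label{trunc}
Let $\delta>0$. There is a $\kappa$ such that the following holds for all
small $\varepsilon$. Let $e_i'\ge0$ be the elementary divisors of $V^m$
for the norm of $N'$, and let $j=\lfloor(1-\varepsilon)\rho_m\rfloor$.
Then for every $v$
$$
\liminf_m\frac{e_1'+\dots+e_j'}{m\rho_m}\le\delta\,\bd(v),
$$
where the integers $m$ are ordered by divisibility.
\end{proposition}
\begin{proof}
Norms refer to $N$ unless stated otherwise, and we write $\bd$ for
$\bd(v)$. Choose $\gamma'>0$ such that
$B=(1+\gamma')\gamma\Lambda-\gamma'N$ is relatively ample over $H$. On
$X_v$ it has a system with norm between $e^{-c\bd}$ and $1$.

We also have $|\Sigma|\ge e^{-c\bd}$ at the Shilov points. Indeed, fix a
projective embedding of the compactified family. The Shilov points lie
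over the Gauss point of $\PP^n$ under a linear projection whose
coefficients are generic in the Gauss sense. This is a closed condition.
So over $\{\bd\le1\}$ they lie in a compact set of points which are
Zariski dense in their fibers, and we conclude by homogeneity.

Taking general linear combinations in both systems, we get a $\Q$-section
$\tau$ of $N=(1+\gamma')(N-\gamma\Lambda)+B$ on $X_v$ with
$$
|\tau|\le|V|^{1+\gamma'}\ \text{ everywhere},\qquad
|\tau|\ge e^{-c\bd}\ \text{ at the Shilov points}.
$$
Here $c$ and $\gamma'$ do not depend on $\varepsilon$, $\kappa$ or $v$.

Let $\Gamma_m$ be the $\cO_K$-span of $V^m$. Choose a basis of it which is
orthogonal for $N'$. Rescale its first $j$ elements to $N'$-norm one, and
let $\Gamma'\supset\Gamma_m$ be the resulting module. The length of
$\Gamma'/\Gamma_m$ is $e_1'+\dots+e_j'$. Since $e_j'\le e_j\le Cm\bd$,
every $s\in\Gamma'$ satisfies $|s|\le e^{Cm\bd}|V|^m$. It also satisfies
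$|s|\le|V|^m$ wherever $|V|\ge e^{-\kappa\bd}$. Hence
$$
|\tau^as|\le|V|^{m+a}\qquad\text{for } a\ge Cm/(\gamma'\kappa).
$$
So $\tau^as$ lies in the normalization of the algebra generated by $V$. By
(B) this algebra has a non-zero conductor element $\chi$, say of degree
$m_0$. Put $\eta=2C/(\gamma'\kappa)$. For large $m$, multiplication by
$\chi\tau^{\eta m-m_0}$ maps $\Gamma'$ into $\Gamma_{(1+\eta)m}$. It
decreases logarithms of norms by at most $c\eta m\bd+O(1)$.

For a module in degree $m$ put $\Phi=\sum_i(Cm\bd-e_i)_+$. This is the
length of its image modulo the ball $\mathfrak B$ of radius $e^{-Cm\bd}$.
We have shown that
$$
\Phi(\Gamma')\le\Phi(\Gamma_{(1+\eta)m})+(c\eta\bd+o(1))\,m\rho_m .
$$
The module $(\Gamma'\cap\mathfrak B)/(\Gamma_m\cap\mathfrak B)$ is killed
by $e^{-Cm\bd}$. It lies in $\mathfrak B/(\Gamma_m\cap\mathfrak B)$, which
has at most $h^0(X_v,mN)-j$ generators. Therefore
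$$
e_1'+\dots+e_j'\le\Phi(\Gamma')-\Phi(\Gamma_m)
+(C\varepsilon\bd+o(1))\,m\rho_m .
$$
Let $m$ run through a sequence which realizes the upper limit of
$\Phi(\Gamma_m)/m\rho_m$. This upper limit is at most $C\bd$. We obtain
the bound $\bigl(C((1+\eta)^{n+1}-1)+c\eta+C\varepsilon\bigr)\bd$, which
is at most $\delta\bd$ for large $\kappa$ and small $\varepsilon$.
\end{proof}

\section{Asymptotic determinant line bundles}\label{det}
In characteristic zero the numbers $h^0(X_x,mN)$ are locally constant
\cite{siu}, and the section rings of the big adjoint bundle $N$ are
finitely generated, also relatively over a resolution of $H_\Q$
\cite{bchm}. Hence, in sufficiently divisible degrees, the sheaves
$f_*(mN)$ on $H_\Q$ are locally free, commute with base change, and form
an algebra generated in its lowest degree. By \cite{knmu}, $\det f_*(mN)$
is functorially a polynomial in $m$ of degree at most $n+1$, for large
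$m$. Its leading term defines a linearizable $\Q$-line bundle
$$
\theta_\Q=\lim_m\frac{\det f_*(mN)}{m\rho_m}\qquad\text{on }H_\Q .
$$

Let $S_l$ be the group of sections of $l(N+c_2A)$ on $\cX$ of norm at most
one. We choose $c_2$ so large that $S_l$ generates $f_*(lN)$ on $H_\Q$. At
every valued point the span of $S_l$ contains $R_l$.

Fix $\delta>0$, and take $\kappa$ from Proposition~\ref{trunc}. Take
$\varepsilon$ so small that, in addition,
\begin{equation}\label{eps}
\varepsilon(C+\kappa+1)\le\delta,\qquad \varepsilon c_2\le\delta,\qquad
\varepsilon(\alpha/3+\kappa c_0)\le\alpha/24 .
\end{equation}
This fixes $V$ and $N'$, and norms now refer to $N'$. After a boundary
blow-up $\ol H'\to\ol H$, the model $N'$ lives on a flat projective family
over $\ol H'$. We still denote this family and its pull-backs by $f$.

\begin{definition}
A \emph{base} is a regular integral scheme $\ol T$, projective over $\Z$,
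with a morphism to $\ol H'$ such that the preimage $T$ of $H$ is
non-empty. It is \emph{good} if the components of $\ol T\setminus T$ are
regular.
\end{definition}

If $\ol T$ is vertical, then $\Pic(\ol T)_\R=N^1(\ol T)_\R$, and we order
this space by the pseudo-effective cone. In this case an element of
$\cO(T)^*\otimes\R$ is determined by its divisor on $\ol T$. It is trivial
if that divisor is effective.

Choose a sufficiently ample $B$ on the flat family, and $\Q$-sections
$\tau_i$ which generate $B-N'$. On every base, $s\mapsto(s\tau_i^m)$
embeds $f_*(mN')$ as a saturated subsheaf of the globally generated vector
bundle $\cF_m=\bigoplus_if_*(mB)$. We have $c_1(\cF_m)=O(m^{n+1})$.
Normalization is finite, so at a divisorial valuation the norm induced by
$\cF_m$ differs from the supremum norm by a factor bounded independently
of $m$. This changes determinants by $O(m^n)$ and will be ignored. Put
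$\Delta=(\kappa+1)\bd+c_2A$. On a given base and for large $l$, the
elements of $S_l$ are sections of $f_*(lN')(l\Delta)$.

For $l\,|\,m$, let $\cE_{l,m}=\cE_{l,m}(T)\subset\cF_m$ be the saturation
of the image of $S_l^{m/l}\otimes\cO(-m\Delta)$. We write
$$
\Lim a_{l,m}=\lim_l\lim_m\frac{a_{l,m}}{m\rho_m},
$$
with integers ordered by divisibility. We call $a_{l,m}$ \emph{negligible}
if the corresponding upper limit of $|a_{l,m}|$ is zero. By
Proposition~\ref{depth} the rank of $\cE_{l,m}$ is $(1+o(1))\rho_m$ in
this iterated limit.

\begin{lemma}\label{fixed}
Fix a base and a degree $l$.
\begin{itemize}
\item[(i)] The sections $S_l^{m/l}$ generate $\cE_{l,m}$ outside a divisor
independent of $m$. At each divisorial valuation their finite elementary
divisors are $O(m)$.
\item[(ii)] The subsheaf generated by products of local sections of
$\cE_{l,l_1}$ has colength $O(m^{n+1}/l_1)$ in $\cE_{l,m}$ along each
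component of that divisor.
\end{itemize}
\end{lemma}
\begin{proof}
Over a dense open set, the algebra generated by $S_l$ is flat, and its
fibers are integral and inject into the section rings of the fibers of
$f$. This gives the first claim. By (B), the norm defined by $S_l^{m/l}$
is equivalent, uniformly in $m$, to the supremum norm for the weight of
$S_l$. The latter is a maximum over finitely many points at which $S_l$
does not vanish. At these points the weight of $S_l$ differs from $N'$ by
a constant. This proves (i).

For (ii), apply Lemma~\ref{count} to an orthonormal basis of
$\cE_{l,l_1}\otimes K$. All but $O(m^n/l_1)$ elementary divisors of the
subsheaf are $O(m/l_1)$. The others are $O(m)$ by (i), uniformly in $l_1$.
\end{proof}

We define the $\R$-line bundle
$$
\ol\theta_T=\Lim\det\cE_{l,m}
$$
on $\ol T$, and denote its restriction to $T$ by $\theta_T$. Let us check
that the limit exists. Determinants of the graded pieces of a finitely
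generated algebra are eventually polynomial. So the inner limit exists by
Lemma~\ref{fixed}(ii).

If $T$ is vertical, then $\cE_{l,m}(m\Delta)$ is generically generated by
global sections. Hence its first Chern class increases with $l$. Since
$c_1(\cE_{l,m})\le c_1(\cF_m)$, the outer limit exists.

If $T$ is horizontal, then $\cE_{l,m}=f_*(mN')$. Its determinant is an
extension of the polynomial of \cite{knmu}, plus a divisor with fixed
support in $\ol T\setminus T_\Q$. We take the limit of the coefficients of
this divisor. In this way $\theta_T$ is identified with $\theta_\Q$ over
$T_\Q$.

Let $\fp_{l,m}$ be the ideal of zeros of the Pl\"ucker map from
$\det\cE_{l,m}$ to the corresponding exterior power of $\cF_m$. Its zero
set has codimension at least two. For a divisorial valuation $v$ of $T$
put
$$
g_T(v)=\Lim v(\fp_{l,m})\ge0 .
$$
For a dominant morphism of bases $\pi:\ol T'\to\ol T$, comparing
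saturations gives
\begin{equation}\label{dominant}
\ol\theta_{T'}=\pi^*\ol\theta_T+\textstyle\sum_Eg_T(\ord_E)E .
\end{equation}
The same comparison shows that the limit $g_T(v)$ exists, because the
exceptional divisors of an alteration of a vertical base are numerically
independent, and in the horizontal case we have convergence of divisors.

\begin{lemma}\label{tail}
Let $v$ be a divisorial valuation of a base, and let $e_i$ be the finite
elementary divisors of $S_l^{m/l}$ at $v$. Then
$\sum_i(e_i-Cm\bd(v))_+$ is negligible.
\end{lemma}
\begin{proof}
After an alteration, $v$ is given by a prime divisor. Let $\Gamma$ be the
span of $S_l^{m/l}$, and let $\cE^\circ_{l,m}$ be the unit ball. The sum
is the length of
$$
\cE^\circ_{l,m}\big/\bigl(\cE^\circ_{l,m}\cap e^{Cm\bd(v)}\Gamma\bigr).
$$
By Proposition~\ref{depth} this module has $o(\rho_m)$ generators. Fix
$l_0$. By Lemma~\ref{fixed}(i), the image of $\cE^\circ_{l_0,m}$ in it is
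killed by $e^{-cm}$, with $c$ independent of $l$. So this image has
negligible length.

The remaining quotient is zero in the horizontal case. In the vertical
case its length is at most the order at $v$ of a non-zero section of
$\det\bigl((\cE_{l,m}/\cE_{l_0,m})(m\Delta)\bigr)$. This order is bounded
by a constant times the degree of that bundle, and $\Lim$ of the degree
tends to zero as $l_0$ grows.
\end{proof}

The next statement contains the vanishing of the Lelong numbers in the
interior.

\begin{proposition}\label{lelong}
For every base and every divisorial valuation $v$,
$$
g_T(v)+v\|\ol\theta_T+\varepsilon\Delta\|\le2\delta\,\bd(v).
$$
\end{proposition}
\begin{proof}
Let $m$ run through a sequence given by Proposition~\ref{trunc}. Choose
$j=\lfloor(1-\varepsilon)\rho_m\rfloor$ elements of $V^m$ whose wedge
product has maximal norm at $v$. Complete them to a generic basis of
$\cE_{l,m}$ by $j'=(\varepsilon+o(1))\rho_m$ elements of $S_l^{m/l}$. By
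Lemma~\ref{tail} this can be done so that $-\log$ of the norm increases by
at most $j'Cm\bd(v)$, up to a negligible term.

The wedge product is a section $s$ of $\det\cE_{l,m}+j'm\Delta$. Up to
negligible terms,
$$
v(s)+v(\fp_{l,m})\le\delta\,\bd(v)\,m\rho_m+j'm(C+\kappa+1)\,\bd(v).
$$
Now pass to the limit and use \eqref{eps}.
\end{proof}

\section{Base change and descent}\label{descent}
For $w\in T^\an$, let $g_T^*(w)$ be the lower limit of $g_T(v)$ as the
divisorial valuation $v$ tends to $w$. The function $g_T^*$ is lower
semicontinuous, and $0\le g_T^*\le2\delta\bd$. We equip $\theta_T$ with
the weight $\psi_T=\ol\theta_T+g_T^*$.

\begin{lemma}\label{upper}
Let $T$ be vertical. Let $\cE'_m\subset f_*(mN')$ be subsheaves of rank
$(1+o(1))\rho_m$, along a sequence of increasingly divisible $m$. Then
every limit of $c_1(\cE_m')/m\rho_m$ is at most $\ol\theta_T$.
\end{lemma}
\begin{proof}
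We work on the geometric generic fiber. Choose a non-zero
$\sigma=\sigma_0u^\gamma\in\Sigma U^\gamma$, and let $\eta>0$ be rational.
By (C) there is a $k$ with $\fb(jkN)\subset\fb(k(N+\eta\gamma\Lambda))^j$
for all $j$. Apply Corollary~\ref{span}(ii) to the system for $N$ given by
a rescaled basis of $\sigma_0^{\eta k}H^0(k(N+\eta\gamma\Lambda))$. We
find an $l$ such that multiplication by $\sigma^{2\eta m}$ embeds
$\cE'_m(-2\eta m\Delta)$ into $\cE_{l,(1+2\eta)m}$. The cokernel has rank
$O(\eta)\rho_m$, and it is generically generated after twisting by
$(1+2\eta)m\Delta$. Take first Chern classes, and let $m$ and $l$ grow and
$\eta\to0$.
\end{proof}

\begin{proposition}\label{basechange}
For every morphism $u:\ol T'\to\ol T$ of good bases there is a unique
isomorphism $\iota_u:u^*\theta_T\to\theta_{T'}$, compatible with
$\theta_\Q$, under which
\begin{equation}\label{isom}
u^*\psi_T=\ol\theta_{T'}+g_{T'}
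\end{equation}
at all divisorial valuations of $T'$. These isomorphisms are compatible
with composition.
\end{proposition}
\begin{proof}
\emph{Reduction to a divisor.} Embed $\ol T'$ in $\PP^e\times\ol T$ in
codimension at least two, with ideal $I$. Let $\ol T_0$ be the blow-up of
$I$. Its exceptional divisor $D$ is a projective bundle over $\ol T'$. We
identify the boundary components $E$ of $\ol T'$ with their preimages in
$D$. Blow up each $E\subset D$ successively $t$ times, always inside the
strict transform of $D$. This gives a base $\ol T_t$ containing an
isomorphic copy of $D$. The last exceptional divisor over $E$ defines the
monomial valuation $v_{E,t}$ with $v_{E,t}(I_E)=1$ and $v_{E,t}(I)=t$.
Since $g_T(\ord_D)=0$, formula \eqref{dominant} gives
\begin{equation}\label{restr}
\ol\theta_{T_t}|_D=\ol\theta_T|_D+\textstyle\sum_Eg_T(v_{E,t})E .
\end{equation}

The schemes $E\subset\ol T'\subset\PP^e\times\ol T$ are regular. Hence the
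valuation ideals of $v_{E,t}$ are the ideals $\sum_{i+tk\ge a}I_E^iI^k$.
It follows that
$$
g_T(v)\ge g_T(v_{E,t})\cdot\min\bigl(v(I_E),v(I)/t\bigr)
$$
for every valued point $v$ of $\PP^e\times T$ over a divisorial valuation
of $T$. The minimum is continuous in $v$ and equals $1$ at $\ord_E$. By
(A) we get $g_T^*(\ord_E)\ge g_T(v_{E,t})$. Since $v_{E,t}\to\ord_E$,
\begin{equation}\label{limit}
g_T^*(\ord_E)=\lim_tg_T(v_{E,t}).
\end{equation}

\emph{Convergence.} We claim that $\ol\theta_{T_t}|_D\to\ol\theta_D$ as
$t\to\infty$. The reflexive sheaf $\cE_{l,m}(T_t)$ restricts to a subsheaf
of $f_*(mN')$ on $D$, and its determinant commutes with this restriction.
Suppose first that $D$ is vertical. Then
$\ol\theta_{T_t}|_D\le\ol\theta_D$ by Lemma~\ref{upper}.

For the opposite estimate let $\eta>0$. Choose $l_0$ such that the
normalized rank and determinant of $\cE_{l_0,m}(D)$ are asymptotically
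within $\eta$ of $1$ and $\ol\theta_D$. Then choose $l_1$ such that the
colengths in Lemma~\ref{fixed}(ii) for $\cE_{l_0,l_1}(D)$ are at most
$\eta m\rho_m$.

Generators of $\cE_{l_0,l_1}(D)$ at the generic point of $E$ lift to
sections of $\cE_{l_0,l_1}(T_0)$ at the generic point of $D$. A function
which is regular at the generic point of $D$, and whose restriction to $D$
is regular along $E$, becomes regular at the generic point of $E$ in
$\ol T_t$ for large $t$. So for large $t$ all these generators lift to
local sections of $\cE_{l_0,l_1}(T_t)$. Fix such a $t$.

For a multiple $l$ of $l_1$, let $\cA_m\subset\cE_{l,m}(T_t)$ be the
algebra generated in degree $l$ by $\cE_{l_0,l_1}(T_t)^{l/l_1}$ and
$S_l\otimes\cO(-l\Delta)$. Its colength along $D$ is negligible by
Lemma~\ref{tail}. Let $\cK_m$ and $\cW_m$ be the kernel and the image of
$\cA_m|_D\to\cF_m|_D$. Since $\cA_m$ is torsion free, we get, up to
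negligible terms,
$$
c_1(\cE_{l,m}(T_t))|_D\ \ge\ c_1(\cA_m)|_D\ =\ c_1(\cK_m)+c_1(\cW_m).
$$

There is an ample $B$ on $\ol T_t$, independent of $l$, such that
$\cA_l(lB)$ is globally generated. The graded ideal $\cK$ is finitely
generated, so $\cK_m((m+O(1))B)$ is globally generated. Its rank is
$o(\rho_m)$. Hence $c_1(\cK_m)\ge0$ up to a negligible term.

The sheaf $\cW_m\cap\cE_{l_0,m}(D)$ agrees with $\cE_{l_0,m}(D)$ outside
the fixed divisor of Lemma~\ref{fixed}(i). Along the boundary its colength
is at most $\eta m\rho_m$, by the choice of $l_1$ and $t$. Along the
finitely many interior components the colength is negligible, by
Lemma~\ref{tail} on $D$. The quotient of $\cW_m$ by this sheaf has rank
$O(\eta)\rho_m$, and it is generically generated after twisting by
$m\Delta$. Altogether $\ol\theta_{T_t}|_D\ge\ol\theta_D-O(\eta)$, with a
constant independent of $t$. This proves the claim for vertical $D$.

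If $D$ is horizontal, $\cE_{l,m}(T_t)|_D\to\cE_{l,m}(D)$ is generically an
isomorphism, and $\ol\theta_D-\ol\theta_{T_t}|_D$ is $\Lim$ of its divisor
of colengths. The image contains $\cW_m$. So this limit is supported on
the boundary, with coefficients between $0$ and $\eta$. The claim follows
again.

\emph{Conclusion.} The claim, \eqref{restr} and \eqref{limit} give
$$
\ol\theta_{T'}=u^*\ol\theta_T+\textstyle\sum_Eg_T^*(\ord_E)E .
$$
This defines $\iota_u$, and \eqref{isom} holds along all prime divisors of
$\ol T'$. Any other divisorial valuation is given by a divisor on a good
alteration $\ol T''$ of $\ol T'$. The isomorphism for $T''\to T$ agrees
with the composite of $\iota_u$ and \eqref{dominant}, because they differ
by a real unit whose divisor is exceptional over $\ol T'$. This proves
\eqref{isom}.

By lower semicontinuity, \eqref{isom} implies $u^*\psi_T\le\psi_{T'}$
everywhere. For a further morphism $u':T''\to T'$, the two isomorphisms
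from the pull-back of $\theta_T$ to $\theta_{T''}$ therefore differ by a
real unit with effective divisor. If $T''$ is vertical, this unit is
trivial. If $T''$ is horizontal, both isomorphisms are determined by
$\theta_\Q$.
\end{proof}

Good bases form h-hypercoverings of $H$. By (D), the $\theta_T$ are the
pull-backs of an $\R$-line bundle $\theta$ on $H$ which extends
$\theta_\Q$. By \eqref{isom}, the $\psi_T$ define a weight $\psi$ on
$\theta$ at all divisorial points of $H$.

\begin{lemma}\label{linear}
The bundle $\theta$ is a real combination of $G$-linearized line bundles.
If $x\in H(k)$ for a finite field $k$, then
$\psi(gx)\ge\frac\alpha6\log|g|$ at all divisorial valuations of $G_k$.
\end{lemma}
\begin{proof}
For regular $T$, the schemes $G\times T$ and $T$ have the same units and
the same line bundles. By (D), an $\R$-line bundle on $G\times H$ which is
trivial over $\Q$ therefore comes from $H$. Let $a$ be the action and $p$
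the projection. Then $a^*\theta-p^*\theta$ is trivial over $\Q$ and along
the unit section, hence trivial. So $\theta$ is a real combination of line
bundles $B$ with $a^*B\simeq p^*B$. Such an isomorphism, normalized along
the unit section, is a linearization, because all units on
$G\times G\times H$ come from $H$.

Let $T$ be a good base which is an alteration of $G_k$, mapping to $H$ by
$g\mapsto gx$. The family over $T$ is constant. Hence
$\det f_*(mN')=\sum\phi_m(\ord_E)E$, where $\phi_m$ is $-\log$ of the norm
of a constant generator. The function $\phi_m$ depends only on the induced
valuation of $G_k$. Along a subsequence, $\phi_m/m\rho_m$ converges to a
function $\phi$ at all divisorial valuations.

Lemma~\ref{upper} gives $\sum\phi(\ord_E)E\le\ol\theta_T$. The opposite
inequality holds because $f_*(mN')/\cE_{l,m}$ has rank $o(\rho_m)$ and is
generically generated by constant sections, whose poles have order $O(m)$.
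As this applies to all such $T$, the weight $\psi$ equals $\phi$ in some
trivialization of $\theta_T$. This trivialization differs from the one
given by the linearization by a real unit on $T$. The orders of this unit
depend only on the induced valuations of $G_k$. So it equals its
normalized norm, which is a real unit on $G_k$ and hence trivial.

Finally, the unit ball of $N'$ contains $V^m$. It also contains
$e^{-\kappa m\bd}$ times the unit ball of $N$. By Proposition~\ref{depth},
$$
\phi\ge2d\alpha^2A+c_1\bd
-(1-\varepsilon)\bigl(c_1\bd-\tfrac\alpha3\log|g|\bigr)
-\varepsilon\kappa\bd .
$$
By \eqref{orbit}, \eqref{eps} and the choice of $\alpha$, this is at least
$(\frac\alpha3-\frac\alpha8-\frac\alpha{24})\log|g|$.
\end{proof}

\section{A criterion for quasi-projectivity over $\Z$}\label{crit}
We keep $H\subset\ol H$, $\bd$ and $A$. The criterion does not involve the
family $\cX$. Let $\theta$ now be any linearized $\Q$-line bundle on $H$,
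with a weight $\psi$ defined at the divisorial points.

\begin{condition}[\bf P]
The pair $(\theta,\psi)$ satisfies (P) with constants $\beta,\delta>0$ if
the following hold.
\begin{enumerate}
\item[(i)] For every integral closed $Y\subset H$ there are a regular
projective alteration $\ol T\to\ol Y$ and a $\Q$-line bundle $\Theta_T$ on
$\ol T$ extending the pull-back of $\theta$, such that
$|\psi-\Theta_T|\le\delta\bd$ at all divisorial points of $T$, and
$v\|\Theta_T\|\le\delta\bd(v)$ for all divisorial valuations $v$ of $T$.
\item[(ii)] For $x\in H(k)$ with $k$ finite, $\psi(gx)\ge\beta\log|g|$ at
all divisorial valuations of $G_k$.
\end{enumerate}
\end{condition}

The first step of the proof of Theorem~\ref{main} is summarized as
follows.

\begin{theorem}\label{bundle}
For all small $\delta>0$ there is a pair which satisfies (P) with
constants $\alpha/7$ and $4\delta$.
\end{theorem}
\begin{proof}
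Take $(\theta,\psi)$ from Section~\ref{descent}, and write
$\theta=\sum a_iB_i$ with linearized line bundles $B_i$. Extend the $B_i$
to a boundary blow-up of $\ol H$. On it choose an ample model $A_1$ with
$A-\bd\le A_1\le A$. Choose very small real $b_i$ with $a_i+b_i\in\Q$, and
put
$$
B=\delta A+\delta A_1+\textstyle\sum b_iB_i .
$$
Then $B-\delta A$ is ample, and $\theta+B$ is rational and linearized. The
weight $\psi+B$ satisfies (ii), by Lemma~\ref{linear} and \eqref{orbit}.

For (i), take a good base $\ol T$ that maps to this blow-up. Put
$\Theta_T=\ol\theta_T+B+D_T$, where $D_T$ is a real boundary divisor
between $\delta\bd$ and $2\delta\bd$ that makes $\Theta_T$ rational. By
\eqref{eps}, $\Theta_T-\ol\theta_T-\varepsilon\Delta$ is the sum of a nef
class and a divisor between $0$ and $2\delta\bd$. Now both estimates
follow from Proposition~\ref{lelong}.
\end{proof}

\begin{theorem}\label{criterion}
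For every $\beta>0$ there is a $\delta>0$ with the following property. If
some pair satisfies (P) with constants $\beta$ and $\delta$, then $H/G$ is
quasi-projective over $\Z$.
\end{theorem}

\section{Proof of the criterion}\label{proofcrit}
On a space which is not proper, ampleness does not descend along
alterations, or even from the normalization. We therefore construct a nef
model by gluing. It is important that the constants below do not depend on
the alterations.

\begin{proposition}\label{glue}
Assume (P)(i). Let $Y\subset H$ be a reduced closed subscheme. There is a
constant $c$, depending only on $\dim\ol Y$, such that $\theta+c\delta A$
has a nef rational model $\chi$ on $Y$ with
$$
|\chi-\psi-c\delta A|\le c\delta\bd
$$
at all divisorial points of $Y$.
\end{proposition}
\begin{proof}
Write $\psi_c=\psi+c\delta A$. Let $\pi:\ol T\to\ol Y$ be the disjoint
union of the alterations of the components. Choose an ample $\Q$-divisor
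$A_T$ with $\pi^*A-A_T$ effective. Choose a generically trivial ideal
$\fc$ on $\ol Y$ which lies in the conductor of the normalization and
satisfies $v(\fc)\ge v(\pi^*A-A_T)$. We regard $\fc$ as a function of $v$.
Let $Z\subset Y$ be its zero set.

\emph{Sections away from $Z$.} For all rational $c'>0$ and all $\eta>0$
there is a system $W$ for $\theta+c'\delta A$ on $Y$ with
\begin{equation}\label{sections}
\psi_{c'}-2\delta\bd-\eta\fc\ \le\ \varphi_W\ \le\ \psi_{c'}+\delta\bd .
\end{equation}
Indeed, apply Lemma~\ref{reg} to $\Theta_T+\eta'A_T$ with $\eta'$ small,
and multiply by the section of $\eta'(\pi^*A-A_T)$. The coefficients of
the characteristic polynomials of these sections give a system on the
normalization of $Y$. Its weight at a point is the maximum of the previous
weight over the preimages in $T$. Multiply high powers of its elements by
global generators of a twist of $\fc$ by a multiple of $A$. The products
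are sections on $Y$. Finally multiply by a generating system for the
missing multiple of $A$.

\emph{A model near $Z$.} By induction there is a nef model on $Z$, with a
constant $c$. If $Z$ is empty we take $c=0$. Extend this model to a model
$\chi$ on $Y$. This is possible because the difference of two models is a
rational combination of boundary ideals, and these ideals extend.

The continuous function $|\chi-\Theta_T-c\delta A|$ on $T^\an$ is at most
$(c+1)\delta\bd$ over $Z$. By compactness and homogeneity there is an
integer $R$ such that it is at most $(c+2)\delta\bd$ wherever
$\fc\ge R\bd$. Subtract from $\chi$ a large multiple of
$\max(0,(R+1)\bd-\fc)$. This does not change $\chi$ on $Z$, and now
$\chi\le\psi_c+(c+3)\delta\bd$ everywhere. Put
$$
\chi'=\chi+(c+6)\delta(A-\bd),\qquad c'=2c+6 .
$$
Then $\chi'$ is nef on $Z$, and
\begin{equation}\label{near}
\begin{aligned}
\chi'&\le\psi_{c'}-3\delta\bd&&\text{everywhere},\\
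\chi'&\ge\psi_{c'}-(2c+9)\delta\bd&&\text{where }\fc\ge(R+1)\bd .
\end{aligned}
\end{equation}

\emph{Gluing.} Let $\ol Y'$ be a blow-up on which $\chi'$ is a $\Q$-line
bundle, and let $\ol Z'$ be the closure of $Z$ in it. Outside $\ol Z'$ the
ideal $\fc$ vanishes only on the boundary. So there is an $R'\ge R+1$ such
that $\fc\le R'\bd$ at all valued points with center outside $\ol Z'$.
Only now we choose $W$ as in \eqref{sections}, with $\eta=\delta/R'$, and
put
$$
\chi''=\max(\chi',\varphi_W).
$$
This is a model. It is obtained by blowing up the fractional ideal
generated by $W$ and by local generators of $\chi'$. By \eqref{sections}
and \eqref{near}, the system $W$ generates $\chi''$ over the complement of
$\ol Z'$.

Let $\Gamma$ be a curve in a closed fiber of this blow-up over $\Z$. If
$W$ generates $\chi''$ at the generic point of $\Gamma$, then
$\chi''\cdot\Gamma\ge0$. Otherwise $\Gamma$ maps into $\ol Z'$, and the
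natural map $\chi'\to\chi''$ is an isomorphism at its generic point. Then
$\chi''\cdot\Gamma\ge\chi'\cdot\Gamma\ge0$. Thus $\chi''$ is nef.

Finally, $|\chi''-\psi_{c'}|\le(2c+9)\delta\bd$. For the lower bound use
\eqref{near} where $\fc\ge(R+1)\bd$, and \eqref{sections} elsewhere. So
$\chi''+3\delta A$ is the required model, with constant $2c+9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Apply Proposition~\ref{glue} to $Y=H$. On the blow-up that carries the nef
model choose an ample model $A_1$ with $A-\bd\le A_1\le A$, and add
$\delta A_1$. We get an ample model $\chi$ of the linearized bundle
$B=\theta+(c+1)\delta A$. If $2(c+1)c_0\delta\le\beta/2$, then (P)(ii) and
\eqref{orbit} give
$$
\chi(gx)\ge\tfrac\beta2\log|g|
$$
for every point $x$ over a finite field $k$. This is an inequality between
models, so it holds at all valued points of $G_k$.

The sections of a high multiple of $\chi$ lie in a finitely generated
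$G$-module of sections of that multiple of $B$ on $H$. This module defines
an equivariant immersion of $H$ into a projective space over $\Z$. Let
$\hat x$ be a lift of $x$ to the affine cone. Whenever $|g|>1$, the
inequality shows that some coordinate of $g\hat x$ has absolute value
greater than one. By the valuative criterion, the orbit map of $\hat x$ is
proper. So all closed points of $H$ are stable, and therefore all points
are. By Seshadri's theorem \cite{se}, the stable locus of the closure of
$H$ has a geometric quotient which is quasi-projective over $\Z$. It
contains $H/G$ as an open subscheme.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We drop the assumption that $H$ is reduced and connected. Let $H_1$ be the
reduced preimage of $M'$ in $H$. Theorems~\ref{bundle} and
\ref{criterion}, applied to its connected components, show that
$M_1=H_1/G$ is quasi-projective over $\Z$.

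The map $M_1\to M'$ is a finite universal homeomorphism. It is an
isomorphism over $\Q$, because $M'_\Q$ is reduced. By (D), a power of an
ample line bundle on $M_1$ descends to $M'$, which is a scheme by
\cite[Tag~07VV]{stacks}. Powers of its sections descend as well
\cite[\S1.2]{w1}, and affine non-vanishing loci remain affine by
Chevalley's theorem. So the descended bundle is ample, and $M'$ is
quasi-projective. Taking $M'=M_{red}$ shows that $M$ is a scheme.
\end{proof}

\end{document}
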